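# Instance optimality of adaptive boundary and finite element methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that adaptive Galerkin methods for the single-layer equation of the Laplace and Helmholtz operators in two and three dimensions are instance optimal: each generated mesh is, up to constants, as good as the best mesh of comparable size. For an algorithm driven by Faermann-type indicators, this holds for the energy error itself and for every right-hand side in $H^{1/2}$, with no saturation assumption, oscillation term or coarsening. The standard algorithms are instance optimal for every Dörfler parameter $\theta\in(0,1)$: the residual algorithm with respect to its estimator, and the two-level algorithm with respect to the energy error under the classical saturation assumption. The same counting argument shows that the standard adaptive finite element method is instance optimal in every dimension. Finally, we show that vanishing data oscillation does not imply saturation for boundary elements.

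## 1. Introduction

Let $\mathbb T$ be the set of admissible refinements of a mesh $T_0$, let $N(T)=\#T-\#T_0$, and let $Q(T)$ measure the error on $T$. A sequence of meshes $(T_\ell)$ is **instance optimal for $Q$** if
$$
N(T_\ell)\ge C\,N(T)\quad\Longrightarrow\quad Q(T_\ell)\le C\,Q(T)\qquad\text{for all }\ell\text{ and all }T\in\mathbb T, \tag{1}
$$
with $C$ independent of the data. This implies *rate optimality*, which says only that every attainable algebraic rate is attained.

### Previous results

For boundary element methods (BEM), the known results concern rates.

- Praetorius, Ruggeri and Stephan [PRS] proved rate optimality of the two-level algorithm for small $\theta$, under a strengthened saturation assumption.
- The weighted-residual algorithm is rate optimal for small $\theta$ and $H^1$ data [FKMP, Ga, BBHP]. The rates refer to the estimator, or to the error plus an oscillation of the residual. The recent result [BFPP] on functional estimators has the same restrictions. Optimal rates for the energy error are known in two dimensions for smoother data [AFFKP].
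- The Faermann estimator is equivalent to the energy error [Fa], but the algorithm it drives is only known to converge [FFMPS].
- Optimal energy-norm rates are also known for wavelet discretizations [DHS].

For finite elements, Diening, Kreuzer and Stevenson [DKS] proved (1) for the two-dimensional Poisson problem with a modified maximum marking; see [IP] for higher degree. For the standard markings, Diening and Storn [DS] recently proved rate optimality for every $\theta<1$, and Li [Li] proved rate optimality of maximum marking. Li records instance optimality of maximum marking beyond two dimensions as open. Feischl, Gräßle and Niederkofler [FGN] prove instance optimality of a space-time Radau algorithm organized in phases with an acceptance test.

### What is new

1. There is an adaptive BEM without coarsening that is instance optimal for the energy error, for all data (Theorem 1).
2. The standard residual and two-level BEM are instance optimal for every $\theta<1$ (Theorem 2). For the single-layer equation, this replaces the rates in [PRS] by (1), removes the smallness of $\theta$, and replaces the strengthened saturation assumption by the classical one.
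3. The standard adaptive finite element method is instance optimal in every dimension and polynomial degree, for Dörfler marking and for maximum marking (Theorem 3).
4. The principle of Dörfler and Nochetto [DN], that small data oscillation implies saturation, fails for BEM (Theorem 4).

As in [PRS], solves and integrals are exact, and we count elements rather than operations.

The main idea is to charge each adaptive step to those bisections of the competing mesh $T$ that the algorithm itself performs soon afterwards. This requires an error bound on the finest common coarsening of two meshes. The lattice viewpoint comes from [DKS] and the comparison principle from [St1]. The charging was suggested by Zhang's analysis of orthogonal matching pursuit [Zh].

## 2. Setting and results

We write $a\lesssim b$ for $a\le Cb$ with $C$ independent of the data and of the meshes, and $a\simeq b$ for a two-sided bound. The norm of $L^2(\omega)$ is $\|\cdot\|_\omega$.

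### 2.1 Meshes

Let $T_0$ be a conforming simplicial mesh of an $n$-dimensional polyhedral domain or surface. Elements are closed, and $h_K=|K|^{1/n}$. For $n\ge2$ we use newest vertex bisection, initialized as in [BDD, KPP, St2] or [DGS]. For $n=1$ we halve intervals.

A *partition* $P$ results from $T_0$ by finitely many bisections. Let $S(P)$ be the set of simplices that were bisected, so that $N(P)=\#S(P)$. Write $P\le P'$ if $S(P)\subset S(P')$, and define
$$
S(P\vee P')=S(P)\cup S(P'),\qquad S(P\wedge P')=S(P)\cap S(P').
$$
Every element of $P\wedge P'$ belongs to $P$ or to $P'$.

The set $\mathbb T$ of *meshes* consists of the conforming partitions. For $n=1$ we require, as in [AFFKP], that length ratios of neighbours be at most twice the largest such ratio in $T_0$. Meshes are uniformly shape regular, and $\mathbb T$ is closed under $\vee$. Each partition $P$ has a coarsest refinement $\operatorname{cl}(P)\in\mathbb T$. If $P_j\ge T_j$ and $T_{j+1}=\operatorname{cl}(P_j)$, the closure estimate in the cited works gives
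$$
N(T_\ell)\lesssim\sum_{j<\ell}\big(N(P_j)-N(T_j)\big). \tag{2}
$$
To reduce (2) to its usual form, perform the bisections one at a time, parents first.

### 2.2 The standard loop

Given indicators $\eta_T(K)$, put $\eta_T(R)^2=\sum_{K\in R}\eta_T(K)^2$ and $\eta(T)=\eta_T(T)$. The standard loop solves on $T_\ell$ and marks a set $M_\ell\subset T_\ell$ by one of two rules.

- **Dörfler marking**, $0<\theta<1$: the set $M_\ell$ has minimal cardinality, up to a fixed factor, subject to $\eta_{T_\ell}(M_\ell)^2\ge\theta\,\eta(T_\ell)^2$.
- **Maximum marking**, $0<\mu\le1$: the set $M_\ell$ consists of all $K$ with $\eta_{T_\ell}(K)^2\ge\mu\max_{K'}\eta_{T_\ell}(K')^2$.

It then performs $O(\#M_\ell)$ bisections, including those of all marked elements, and takes the closure. If the estimator vanishes, the mesh stays fixed.

### 2.3 The boundary integral equation

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz polytope, with $\operatorname{diam}\Omega<1$ if $d=2$. Let $\Gamma$ be connected, and either equal to $\partial\Omega$ or a closed polygonal Lipschitz piece of it. Thus $n=d-1$.

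Let $V=V_\kappa:H\to H^{1/2}(\Gamma)$ be the single-layer operator of $-\Delta-\kappa^2$, where $\kappa\ge0$ and $H=\widetilde H^{-1/2}(\Gamma)$. We use the energy norm $\|v\|^2=\langle V_0v,v\rangle$ on $H$ and the Slobodeckij norm $\|\cdot\|_{1/2}$ on $H^{1/2}(\Gamma)$. Let $X_T$ be the space of discontinuous piecewise polynomials of degree at most $p\ge0$.

As in [PRS], we assume that $V$ is invertible and satisfies a uniform discrete inf-sup condition on the spaces $X_T$. Both are automatic for $\kappa=0$. For invertible $V_\kappa$, the second holds once $T_0$ is fine enough.

Given $f\in H^{1/2}(\Gamma)$, let $Vu=f$, let $u_T\in X_T$ be the Galerkin solution, and put $r_T=f-Vu_T$. With $\perp$ denoting $L^2(\Gamma)$-orthogonality,
$$
r_T\perp X_T,\qquad E(T):=\|u-u_T\|\simeq\operatorname{dist}(u,X_T)\simeq\|r_T\|_{1/2}. \tag{3}
$$

Fix a small $\delta>0$, depending only on $\Gamma$ and $T_0$, as specified in Section 4. For a simplex $K$ and a partition $P$, define the Faermann-type quantities
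$$
F(K;g)=\int_K\int_{\Gamma\cap B_{\delta h_K}(x)}\frac{|g(x)-g(y)|^2}{|x-y|^d}\,dy\,dx,\qquad F(P;g)=\sum_{K\in P}F(K;g).
$$

**Algorithm F.** Fix any $q\in(0,1)$. For $\ell=0,1,\dots$:

1. Solve on $T_\ell$. Put $r=r_{T_\ell}$ and $e(K)=F(K;r)$.
2. For a descendant $K$ of $K_0\in T_\ell$, including $K_0$ itself, define $1/\tilde e(K)=\sum_{K'}1/e(K')$. The sum runs over the chain of ancestors $K\subseteq K'\subseteq K_0$. Put $\tilde e(K)=0$ if $e(K)=0$.
3. Start from $P=T_\ell$. While $F(P;r)>qF(T_\ell;r)$, bisect an element of $P$ with maximal $\tilde e$.
4. Put $T_{\ell+1}=\operatorname{cl}(P)$.

Step 3 is Binev's version [Bi] of the Binev–DeVore tree algorithm, applied to the frozen residual. Tree approximation of residuals is also used in wavelet methods [RS]. Each pass needs one Galerkin solve and at most $2\#T_{\ell+1}$ evaluations of $e$.

**Theorem 1.** *For every $f\in H^{1/2}(\Gamma)$ and $q\in(0,1)$, step 3 terminates, $E(T_\ell)$ converges R-linearly to zero, and Algorithm F is instance optimal for $E$. The constants depend only on $\Gamma,T_0,\delta,p,\kappa,q$ and the inf-sup constant.*

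Next consider the standard estimators. For $f\in H^1(\Gamma)$, the *weighted-residual indicator* is
$$
\eta_T(K)=h_K^{1/2}\|\nabla_\Gamma r_T\|_K .
$$
For $p=0$, let $\widehat T\in\mathbb T$ be obtained by $d-1$ generations of bisection of each element. Let $\varphi_{K,i}\in X_{\widehat T}$ be the $2^{d-1}-1$ Haar functions on $K$. They take the values $\pm1$, have mean zero and are $L^2$-orthogonal. The *two-level indicator* is $\tau_T(K)=\tau(K;r_T)$, where
$$
\tau(K;g)^2=\sum_i|\langle g,\varphi_{K,i}\rangle|^2/\|\varphi_{K,i}\|^2 .
$$
With this indicator, marked elements are refined as in $\widehat T$.

**Theorem 2.**

(a) *For $f\in H^1(\Gamma)$, the residual loop with Dörfler marking is instance optimal for $\eta$, for every $\theta\in(0,1)$.*

(b) *Let $f\in H^{1/2}(\Gamma)$. Run the two-level loop with Dörfler marking and any $\theta\in(0,1)$, or with maximum marking and any $\mu\in(0,1]$. Suppose that $E(\widehat T_\ell)\le q_{\rm sat}E(T_\ell)$ for all $\ell$, with $q_{\rm sat}<1$. Then the loop is instance optimal for $E$, with a constant that depends on $f$ only through $q_{\rm sat}$.*

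### 2.4 Further results

Consider $-\Delta u=f\in L^2(\Omega)$ with $u\in H^1_0(\Omega)$, on a bounded Lipschitz polytope in $\mathbb R^n$, $n\ge2$. Initialize $T_0$ as in [DGS], or as in [BDD] if $n=2$. Use Lagrange elements of degree $p\ge1$, and define the indicators and the total error by
$$
\eta_T(K)^2=h_K^2\|f+\Delta u_T\|_K^2+h_K\|[\partial_\nu u_T]\|^2_{\partial K\cap\Omega},
$$
$$
Q(T)^2=\|\nabla(u-u_T)\|_\Omega^2+\sum_{K\in T}\operatorname{osc}(K)^2,\qquad \operatorname{osc}(K)=h_K\min_{\pi\in\mathbb P_{p-1}}\|f-\pi\|_K .
$$

**Theorem 3.**

(a) *The finite element loop with Dörfler marking is instance optimal for $Q$, for every $\theta\in(0,1)$.*

(b) *The same holds for maximum marking with any $\mu\in(0,1]$, provided that refinement creates a vertex inside each marked element, each of its facets, and each of its facet neighbours.*

(c) *Consider the Laplace hypersingular equation $\mathcal Wu=f\in L^2(\Gamma)$ on an open surface, with continuous piecewise polynomials and indicators $h_K^{1/2}\|f-\mathcal Wu_T\|_K$. For sufficiently small $\theta$, Dörfler marking is instance optimal for this estimator.*

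**Theorem 4.** *Let $\Gamma\subset\mathbb R^3$ be a square, split into two triangles along their common refinement edge, and let $\kappa=p=0$. For every $k\ge1$ and $\varepsilon\in(0,1)$ there are $T\in\mathbb T$ and a continuous $T$-piecewise affine $f$ such that*
$$
E(T)>0,\qquad E(T^{(k)})\ge(1-\varepsilon)E(T),\qquad \eta(T)\ge E(T)/\varepsilon .
$$
*Here $T^{(k)}$ is the $k$-fold uniform refinement of $T$, and $\eta$ is the weighted-residual estimator.*

Thus, on general meshes in $\mathbb T$, neither saturation nor efficiency of $\eta$ holds up to the usual data oscillation. The meshes in Theorem 4 need not be generated by an adaptive algorithm.

## 3. The counting argument

**Lemma 5** (cf. [DKS]). *$\mathbb T$ is closed under $\wedge$.*

*Proof.* Let $n\ge2$ and $K,K'\in T\wedge T'$, with $K\in T$, say. Since $K'$ is a union of elements of $T$, the set $K\cap K'$ is a union of faces of $K$. It is convex, so it is empty or a single face of $K$. By symmetry it is also empty or a face of $K'$.

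For $n=1$, the element length on either side of a node is the maximum of the corresponding lengths in $T$ and $T'$. This preserves the bound on ratios. ∎

**Theorem 6.** *Let $Q:\mathbb T\to[0,\infty)$ satisfy $\inf Q=0$. Let $T_0\le T_1\le\cdots$ be meshes, and put $Q_j=Q(T_j)$. Let $m_j,a_j\ge0$, with $m_j\ge1$ whenever $Q_j>0$. Suppose there are $A\ge1$ and $\lambda\in(0,1)$ such that $N(T_\ell)\le A\sum_{j<\ell}m_j$ and:*

- **(C1)** $Q(T')\le AQ(T)$ *whenever* $T\le T'$;
- **(C2)** $Q(T\wedge T')\le A\big(Q(T)+Q(T')\big)$ *for all* $T,T'$;
- **(C3)** $\sum_{j\ge\ell}a_j^2\le AQ_\ell^2$ *for all* $\ell$;
- **(C4)** *if $T'\ge T_j$ and $Q(T')\le\lambda Q_j$, then* $m_jQ_j^2\le A\,a_j^2\big(N(T')-N(T_j)\big)$.

*Then $Q_j\to0$, and (1) holds with $C=1+4A^9\lambda^{-2}$.*

*Proof.* If $Q_j\not\to0$, then (C1) gives $Q_j\ge c>0$ for all $j$. Choose $T$ with $AQ(T)\le\lambda c$. Applying (C4) to $T_j\vee T$ gives $c^2\le Aa_j^2N(T)$ for all $j$, which contradicts (C3). Hence $Q_j\to0$.

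Put $\varepsilon=\lambda/(2A^2)$, and fix $T$ and $\ell$. If $Q(T)\ge\varepsilon Q_j$ for some $j\le\ell$, then $Q_\ell\le A\varepsilon^{-1}Q(T)$ and we are done. So assume that $Q(T)<\varepsilon Q_j$ for all $j\le\ell$.

For $j<\ell$, let $j^+$ be the first index after $j$ with $Q_{j^+}\le\varepsilon Q_j$. Consider the mesh
$$
T'_j=T_j\vee(T\wedge T_{j^+}).
$$
By (C1) and (C2),
$$
Q(T'_j)\le A^2\big(Q(T)+Q_{j^+}\big)\le\lambda Q_j .
$$
Let $c_i=\#\big(S(T)\cap(S(T_{i+1})\setminus S(T_i))\big)$ count the bisections of $T$ that are performed in step $i$. Then
$$
\sum_ic_i\le N(T),\qquad N(T'_j)-N(T_j)=\sum_{j\le i<j^+}c_i .
$$
With $J_i=\{j<\ell:\ j\le i<j^+\}$, condition (C4) yields
$$
\sum_{j<\ell}m_j\le A\sum_ic_i\sum_{j\in J_i}\frac{a_j^2}{Q_j^2}.
$$
If $J_i$ is not empty, let $j_0=\min J_i$. Since $j_0\le i<j_0^+$, we have $Q_i>\varepsilon Q_{j_0}$. Therefore $Q_j\ge Q_i/A>\varepsilon Q_{j_0}/A$ for all $j\in J_i$. By (C3), the inner sum is at most $A^3\varepsilon^{-2}$. Thus
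$$
N(T_\ell)\le A^5\varepsilon^{-2}N(T)=(C-1)N(T).
$$
If also $N(T_\ell)\ge CN(T)$, this forces $T=T_\ell=T_0$, and the conclusion of (1) is trivial. ∎

For the standard loop we take $m_j=\#M_j$ and $a_j=\eta_{T_j}(M_j)$. The bound on $N(T_\ell)$ is then (2). Condition (C4) follows from a comparison property:

**(R$_\theta$)** There is $\lambda\in(0,1)$ such that, whenever $Q_j>0$, $T'\ge T_j$ and $Q(T')\le\lambda Q_j$, some $R\subset T_j$ satisfies
$$
\#R\lesssim N(T')-N(T_j),\qquad \eta_{T_j}(R)^2\ge\theta\,\eta(T_j)^2 .
$$

**Lemma 7.** *Suppose that $Q_j\lesssim\eta(T_j)$ and that (R$_\theta$) holds. Then (C4) holds for Dörfler marking with parameter $\theta$, and for maximum marking with any $\mu$.*

*Proof.* For Dörfler marking, $m_j\lesssim\#R$ and $Q_j^2\lesssim a_j^2$. For maximum marking, as in [Li],
$$
a_j^2\ge\mu\,m_j\max_K\eta_{T_j}(K)^2\ge\mu\theta\,m_j\,\eta(T_j)^2/\#R.\qquad∎
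$$

Now let $X_T$ be nested subspaces of any normed space, and let $u_T\in X_T$ satisfy $\|u-u_T\|\lesssim\operatorname{dist}(u,X_T)$. Consider the *meet inequality*
$$
\operatorname{dist}(u,X_{T\wedge T'})\lesssim\operatorname{dist}(u,X_T)+\operatorname{dist}(u,X_{T'}) \tag{M}
$$
and the following standard axioms [CFPP], for $T\le T'$:

- **(A1)** $|\eta_{T'}(T\cap T')-\eta_T(T\cap T')|\lesssim\|u_{T'}-u_T\|$;
- **(A2)** $\eta_{T'}(T'\setminus T)\le q_0\,\eta_T(T\setminus T')+C\|u_{T'}-u_T\|$, with $q_0<1$;
- **(A3)** $\|u-u_T\|\lesssim\eta(T)$;
- **(A4)** $\sum_{j\ge\ell}\|u_{T_{j+1}}-u_{T_j}\|^2\lesssim\eta(T_\ell)^2$.

**Corollary 8.** *Assume (M), (A1)–(A4), and (R$_\theta$) with $Q=\eta$. Then Dörfler marking with parameter $\theta$ is instance optimal for $\eta$.*

*Proof.* For $T\le T'$, quasi-optimality and (A3) give $\|u_{T'}-u_T\|\lesssim\eta(T)$. So (A1) and (A2) imply (C1).

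For arbitrary $T,T'$, put $T^\wedge=T\wedge T'$. Since $T^\wedge=(T^\wedge\cap T)\cup(T^\wedge\cap T')$, axiom (A1) gives
$$
\eta(T^\wedge)\lesssim\eta(T)+\eta(T')+\|u_T-u_{T^\wedge}\|+\|u_{T'}-u_{T^\wedge}\|.
$$
Quasi-optimality, (M) and (A3) now give (C2).

Finally, (A1), (A2) and the marking give
$$
\eta(T_{j+1})\le\big(1-\theta(1-q_0^2)\big)^{1/2}\eta(T_j)+C\|u_{T_{j+1}}-u_{T_j}\|.
$$
With (A4), this implies $\sum_{j\ge\ell}\eta(T_j)^2\lesssim\eta(T_\ell)^2$. Hence (C3) holds and $\inf\eta=0$. Apply Lemma 7 and Theorem 6. ∎

## 4. Estimates for the single-layer potential

We return to the setting of Section 2.3. For $K\in T\in\mathbb T$, let $x_K$ be its barycentre, let $\omega_K$ be the union of the elements touching it, and put
$$
U_K=\{x\in\mathbb R^d:\operatorname{dist}(x,K)<\delta h_K\}.
$$
We fix $\delta\in(0,1)$ so small that the following hold for all $K\in T\in\mathbb T$.

- **(G1)** $\operatorname{dist}(K,K')\ge2\delta h_K$ for all $K'\in T$ disjoint from $K$.
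- **(G2)** $\Gamma\cap B_{2\delta h_K}(x_K)$ is a flat $(d-1)$-dimensional disc contained in $K$.
- **(G3)** For $0<t\le\delta h_K$ and $g\in H^1(\Gamma)$,
$$
\int_K\int_{\Gamma\cap B_t(x)}\frac{|g(x)-g(y)|^2}{|x-y|^d}\,dy\,dx\lesssim t\,\|\nabla_\Gamma g\|_{\omega_K}^2 .
$$

The first two are standard consequences of shape regularity and the Lipschitz property. After decreasing $\delta$, the third follows from the translation estimate $\|g(\cdot+z)-g\|_{L^2}\le|z|\,\|\nabla g\|_{L^2}$ in bi-Lipschitz charts. We also use that $|\Gamma\cap B_t(y)|\simeq t^{d-1}$ for $y\in\Gamma$ and $t\lesssim1$.

By (G1), the sets $U_K$ have bounded overlap, and $\Gamma\cap U_K\subset\omega_K$. Let $h_T$ be the function equal to $h_K$ on $K$, and extend the mesh size to $\mathbb R^d$ by
$$
\rho_T(x)=\min_{K\in T}\big(h_K+\operatorname{dist}(x,K)\big).
$$
This function is 1-Lipschitz. By (G1) and the comparability of touching elements,
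$$
\rho_T\simeq h_K\quad\text{on }U_K,\qquad K\in T. \tag{4}
$$

Fix an open ball $B$ containing all points within distance $2+\operatorname{diam}\Gamma$ of $\Gamma$. Then $H^{1/2}(\Gamma)$ is the trace space of $H^1(B)$. The single-layer potential $W$ of $w\in H$ satisfies $W|_\Gamma=Vw$, $\|W\|_{H^1(B)}\lesssim\|w\|$, and
$$
\int_B\nabla W\cdot\nabla\overline G-\kappa^2W\overline G=\langle w,G\rangle\qquad\text{for all }G\in H^1_0(B). \tag{5}
$$
Moreover, $V:L^2(\Gamma)\to H^1(\Gamma)$ is bounded. See [Mc] for these facts.

**Lemma 9 (trace and Hardy inequalities).** *For $G\in H^1(B)$,*
$$
\|h_T^{-1/2}G\|_\Gamma\lesssim\|\nabla G\|_B+\|G/\rho_T\|_B .
$$
*If $G|_\Gamma\perp X_T$, then $\|G/\rho_T\|_B\lesssim\|G\|_{H^1(B)}$.*

*Proof.* For the first claim, sum the trace inequalities on the prisms $K\times(0,\delta h_K)\subset U_K$.

For the second we use the pointwise method of [Ha]. Extend $G$ boundedly to $H^1(\mathbb R^d)$, and let $\mathcal M$ be the maximal function of $|\nabla G|$. Fix $x\in B$, put $t=\rho_T(x)\lesssim1$, and choose $y\in\Gamma$ with $|x-y|\le t$.

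Let $Y$ be the union of the elements meeting $B_t(y)$. Since $\rho_T\le3t$ on $B_t(y)$, these elements have size $O(t)$ by (4). Thus
$$
Y\subset B':=B_{Ct}(x),\qquad |Y|\gtrsim t^{d-1},\qquad \int_YG=0 .
$$
Let $G_{B'}$ be the mean of $G$ over $B'$. Since $\Gamma$ lies in finitely many hyperplanes, the scaled $W^{1,1}$ trace and Poincaré inequalities give
$$
|G_{B'}|\le\frac1{|Y|}\int_{\Gamma\cap B'}|G-G_{B'}|\lesssim t^{1-d}\int_{B'}|\nabla G|\lesssim t\,\mathcal M(x).
$$
Also $|G(x)-G_{B'}|\lesssim t\,\mathcal M(x)$ at Lebesgue points. Hence $|G|/\rho_T\lesssim\mathcal M$ almost everywhere, and the maximal theorem finishes the proof. ∎

**Moment correction.** Fix a radial function $0\le b\in C_c^\infty(B_1(0))$ with $b(0)>0$. Extend $\pi\in\mathbb P_p(K)$ constantly in the normal direction, and put
$$
\beta_K\pi(x)=b\big((x-x_K)/(\delta h_K)\big)\,\pi(x).
$$
By (G2), its support meets $\Gamma$ only in $K$, and the supports for different $K$ are disjoint. Scaling gives
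$$
\langle\pi,\beta_K\pi\rangle\simeq\|\pi\|_K^2,\qquad\|\beta_K\pi\|_{H^1(B)}\lesssim h_K^{-1/2}\|\pi\|_K. \tag{6}
$$
Hence each $g\in L^2(\Gamma)$ determines a unique function $\mathcal C_Tg=\sum_K\beta_K\pi_K\in H^1_0(B)$ with
$$
g-\mathcal C_Tg\perp X_T,\qquad\text{and it satisfies}\qquad\|\mathcal C_Tg\|_{H^1(B)}\lesssim\|h_T^{-1/2}g\|_\Gamma. \tag{7}
$$
The operator $\mathcal C_T$ is linear, and $\mathcal C_Tg$ vanishes on every $K$ on which $g\perp\mathbb P_p(K)$.

The next lemma localizes the inverse estimate of [FKMP, AFFKMP], using their splitting into near field and far field.

**Lemma 10.** *Let $w\in X_T$ have potential $W$. For $K\in T$,*
$$
h_K^{1/2}\big(\|w\|_K+\|\nabla_\Gamma Vw\|_K\big)\lesssim\sum_{K'\in T,\ K'\cap K\ne\emptyset}\|W\|_{H^1(U_{K'})}.
$$
*In particular,*
$$
\|h_T^{1/2}w\|_\Gamma+\|h_T^{1/2}\nabla_\Gamma Vw\|_\Gamma\lesssim\|w\|. \tag{8}
$$

*Proof.* Testing (5) with $\beta_K(w|_K)$ and using (6) gives
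$$
h_K^{1/2}\|w\|_K\lesssim\|W\|_{H^1(U_K)}. \tag{9}
$$
Let $w_0=w1_{\omega_K}$, with potential $W_0$. Then $\|\nabla_\Gamma Vw_0\|_K\lesssim\|w_0\|_\Gamma$. The gradient of the kernel is $O(|x-y|^{1-d})$, so for $x\in U_K$,
$$
|\nabla W_0(x)|\lesssim\|w_0\|_{L^\infty}\sum_{K'\subset\omega_K}\log\Big(2+\frac{h_K}{\operatorname{dist}(x,\operatorname{aff}K')}\Big).
$$
It follows that
$$
\|\nabla W_0\|_{U_K}\lesssim h_K^{d/2}\|w_0\|_{L^\infty}\lesssim h_K^{1/2}\|w_0\|_\Gamma .
$$
The function $\nabla(W-W_0)$ solves the homogeneous Helmholtz equation in $U_K$. Interior estimates therefore give
$$
h_K^{1/2}\|\nabla(W-W_0)\|_K\lesssim\|\nabla(W-W_0)\|_{U_K}.
$$
Altogether, $h_K^{1/2}\|\nabla_\Gamma Vw\|_K\lesssim\|\nabla W\|_{U_K}+h_K^{1/2}\|w\|_{\omega_K}$. Now apply (9). ∎

**Lemma 11.** *For any nested sequence of meshes, $\sum_{j\ge\ell}\|u_{T_{j+1}}-u_{T_j}\|^2\lesssim E(T_\ell)^2$.*

*Proof.* We first show that $L=V_0^{-1}(V-V_0)$ is Hilbert–Schmidt on $H$. The difference $Z$ of the Helmholtz and Laplace potentials of $w$ solves $-\Delta Z=\kappa^2W$. By interior regularity, $w\mapsto Z$ is bounded into $H^3(B)$. The embedding $H^3(B)\to H^1(B)$ has singular values $O(i^{-2/d})$, which are square summable for $d\le3$.

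Let $\Pi_j$ be the $H$-orthogonal projection onto $X_{T_j}$, let $D_j=\Pi_{j+1}-\Pi_j$, and let $z_j=u-u_{T_j}$. The Galerkin equations say that $\Pi_j(1+L)z_j=0$. By the inf-sup condition,
$$
\|u_{T_{j+1}}-u_{T_j}\|\lesssim\|\Pi_{j+1}(1+L)z_j\|=\|D_j(1+L)z_j\|\le\|D_ju\|+\|D_jL\|_{\rm HS}\|z_j\|.
$$
Square and sum, using $\sum_{j\ge\ell}\|D_ju\|^2\le E(T_\ell)^2$, $\sum_j\|D_jL\|_{\rm HS}^2\le\|L\|_{\rm HS}^2$, and $\|z_j\|\lesssim E(T_\ell)$ for $j\ge\ell$. ∎

## 5. The two key estimates

**Proposition 12.** *The meet inequality (M) holds for every $u\in\widetilde H^{-1/2}(\Gamma)$.*

*Proof.* Put $T^\wedge=T\wedge T'$, and let $g\in H^{1/2}(\Gamma)$ satisfy $g\perp X_{T^\wedge}$. By duality, it suffices to find a splitting
$$
g=g_1+g_2,\qquad g_1\perp X_T,\qquad g_2\perp X_{T'},\qquad\|g_1\|_{1/2}\lesssim\|g\|_{1/2}.
$$
Indeed, $|\langle u,g\rangle|$ is then bounded by a multiple of $\big(\operatorname{dist}(u,X_T)+\operatorname{dist}(u,X_{T'})\big)\|g\|_{1/2}$.

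Extend $g$ to $G\in H^1(B)$ with comparable norm. Let $\mathcal A=T^\wedge\cap T$ and
$$
\chi(x)=\max_{K\in\mathcal A}\Big(1-\frac{\operatorname{dist}(x,K)}{\delta h_K}\Big)_+ ,
$$
with $\chi=0$ if $\mathcal A$ is empty. For $K\in\mathcal A$, (4) applies to both meshes, so $\rho_T\simeq h_K\simeq\rho_{T^\wedge}$ on $U_K$. Hence
$$
|\nabla\chi|+\chi/\rho_T\lesssim1/\rho_{T^\wedge}.
$$
The Hardy inequality on $T^\wedge$ gives
$$
\|\chi G\|_{H^1(B)}+\|\chi G/\rho_T\|_B\lesssim\|g\|_{1/2}.
$$
Put $g_1=\chi g-\mathcal C_T(\chi g)$. By (7) and the trace inequality on $T$, we have $g_1\perp X_T$ and $\|g_1\|_{1/2}\lesssim\|g\|_{1/2}$.

On $K\in\mathcal A$ we have $\chi g=g\perp\mathbb P_p(K)$, and therefore $g_1=g$. So $g_2=g-g_1$ vanishes on all elements of $\mathcal A$. It is also orthogonal to $X_{T^\wedge}$. Every element of $T'$ either belongs to $T^\wedge$ or lies in an element of $\mathcal A$. Thus $g_2\perp X_{T'}$. ∎

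The second estimate says that $m$ bisections change the residual essentially on only $O(m)$ elements, although $V$ is nonlocal. Diening and Storn [DS] introduced such a concentration property for finite elements and proved it by fractional stability of the Ritz projection. We use a logarithmic cutoff instead.

**Proposition 13.** *Let $\varepsilon>0$, and let $T\le T'$ be distinct meshes. There is a set $R$ with $T\setminus T'\subset R\subset T$ and $\#R\le C_\varepsilon\big(N(T')-N(T)\big)$ such that*
$$
\sum_{K\in T\setminus R}h_K\|\nabla_\Gamma Vw\|_K^2\le\varepsilon^2\|w\|^2\qquad\text{for all }w\in X_{T'}\text{ with }Vw\perp X_T .
$$

*Proof.* **The cutoff.** Write $\rho=\rho_T$. By (4), there is a constant $C_0$ with $h_K\le C_0\rho$ on each $K\in T$. For $\Lambda\ge1$, define
$$
\Phi(x)=\frac1{\rho(x)}\min\Big\{1,\ \min_{K\in T\setminus T'}\frac{(h_K+\operatorname{dist}(x,K))^2}{C_0h_K}\Big\},\qquad\psi=\min\{1,\Lambda^{-1}\log_+\Phi\}.
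$$
Then $\psi=0$ on every $K\in T\setminus T'$. Also $\psi=0$ near $\partial B$, where $\rho\ge1$. Since $h_K+\operatorname{dist}(\cdot,K)\ge\rho$ and $\Phi\le1/\rho$,
$$
|\nabla\psi|\le\frac3{\Lambda\rho},\qquad\psi\rho^2\le\frac1\Lambda. \tag{10}
$$

**The energy bound.** Let $W$ be the potential of $w$. Its trace is orthogonal to $X_T$, so Lemma 9 gives
$$
\|W/\rho\|_B+\|h_T^{-1/2}W\|_\Gamma\lesssim\|w\|. \tag{11}
$$
Let $\psi_0$ be the piecewise constant function equal to $\psi(x_K)$ on $K$. Then $\psi_0W\perp X_T$, and $|\psi-\psi_0|\lesssim1/\Lambda$ on $\Gamma$. By (7) and (11),
$$
\|\mathcal C_T(\psi W)\|_{H^1(B)}=\|\mathcal C_T((\psi-\psi_0)W)\|_{H^1(B)}\lesssim\|w\|/\Lambda .
$$
Put $G=\psi W-\mathcal C_T(\psi W)\in H^1_0(B)$. This function is orthogonal to $X_T$ and vanishes on the elements of $T\setminus T'$. On every other element of $T$, the function $w$ is a polynomial of degree at most $p$. Hence $\langle w,G\rangle=0$, and (5) gives
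$$
\int_B\psi|\nabla W|^2\lesssim\|\nabla W\|_B\|W\nabla\psi\|_B+\int_B\psi|W|^2+\|W\|_{H^1(B)}\|\mathcal C_T(\psi W)\|_{H^1(B)}.
$$
With (10) and (11), we obtain
$$
\int_B\psi\big(|\nabla W|^2+|W|^2\big)\lesssim\|w\|^2/\Lambda. \tag{12}
$$

**The count.** Call $K'\in T$ *bad* if $\psi(x)<1$ for some $x\in U_{K'}$. At such a point, $\Phi(x)<e^\Lambda$ and $\rho(x)\simeq h_{K'}$. There are two cases.

- If $\rho(x)>e^{-\Lambda}$, then $h_{K'}\gtrsim e^{-\Lambda}$. There are $O(e^{\Lambda(d-1)})$ such elements.
- Otherwise there is $K\in T\setminus T'$ for which $s=h_K+\operatorname{dist}(x,K)$ satisfies $s^2<C_0e^\Lambda h_K\rho(x)$. Since $s\ge\rho(x)$ and $s\ge h_K$, this gives
$$
e^{-\Lambda}h_K\lesssim\rho(x)\le s\lesssim e^\Lambda h_K .
$$
So $K'$ has size $\gtrsim e^{-\Lambda}h_K$ and lies in a ball of radius $O(e^\Lambda h_K)$ about $x_K$. Comparing areas, each $K$ accounts for $O(e^{2\Lambda(d-1)})$ such elements.

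Let $R$ consist of all elements of $T$ that touch a bad element. The elements of $T\setminus T'$ are bad, and $1\le\#(T\setminus T')\le N(T')-N(T)$. Hence
$$
\#R\lesssim e^{2\Lambda(d-1)}\big(N(T')-N(T)\big).
$$
If $K\in T\setminus R$, its patch is the same in $T$ and $T'$, and $\psi=1$ on $U_{K'}$ for every $K'$ in that patch. Lemma 10 on $T'$ and (12) therefore bound the sum in the statement by $C\|w\|^2/\Lambda$. Choose $\Lambda\ge C/\varepsilon^2$. ∎

We apply Proposition 13 to $w=u_{T'}-u_T$. By (3), this function satisfies
$$
r_T=r_{T'}+Vw,\qquad Vw\perp X_T,\qquad\|w\|\lesssim E(T). \tag{13}
$$
Note also that $Q=E$ satisfies $\inf Q=0$, (C1) and (C2), by density, (3) and Proposition 12.

## 6. Proof of Theorem 1

The map $g\mapsto F(P;g)^{1/2}$ is a seminorm bounded by $\|g\|_{1/2}$. The sum of $F(\cdot\,;g)$ over the two children of a simplex is at most its value on the parent. In particular, $F(P;g)$ decreases under refinement. We need versions of two known results, and include their proofs.

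**Lemma 14** (cf. [Fa]). *$F(T;r_T)\simeq E(T)^2$ for all $T\in\mathbb T$.*

*Proof.* By (3), it suffices to show $\|g\|_{1/2}^2\lesssim F(T;g)$ for $g\perp X_T$. Since $g$ has mean zero on $K$,
$$
h_K^{-1}\|g\|_K^2\lesssim h_K^{-d}\int_K\int_K|g(x)-g(y)|^2\,dy\,dx\lesssim F(K;g).
$$
For the last step, cut the segment $[x,y]$ into a fixed number of equal pieces shorter than $\delta h_K$, use the triangle inequality, and change variables to the endpoints of each piece.

The pairs $x\in K$, $y\in K'$ omitted from $F(T;g)$ satisfy $|x-y|\ge\delta h_K$. For such pairs,
$$
h_{K'}\lesssim\rho_T(y)\le\rho_T(x)+|x-y|\lesssim|x-y|.
$$
Since $\int_{\Gamma\setminus B_t(x)}|x-y|^{-d}\,dy\lesssim1/t$, they contribute at most $C\|h_T^{-1/2}g\|_\Gamma^2\lesssim F(T;g)$ to $\|g\|_{1/2}^2$. ∎

**Lemma 15** (cf. [Bi]). *Let $P^*$ result from $T_\ell$ by $\nu\ge1$ bisections. Let $P$ result from $2\nu$ greedy bisections as in step 3, ignoring the stopping rule. Then $F(P;r)\le2F(P^*;r)$.*

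*Proof.* Let $S$ and $S^*$ be the sets of simplices bisected in passing from $T_\ell$ to $P$ and to $P^*$. Put $t=\max_{K\in P}\tilde e(K)$. If $t=0$, then $F(P;r)=0$, so assume $t>0$. The running maximum of $\tilde e$ does not increase, so $\tilde e\ge t$ on $S$.

For $K\in S$, let $\nu_K$ count the members of $S$ contained in $K$. We claim that
$$
\nu_K-1\le e(K)\big(1/t-1/\tilde e(K)\big).
$$
For a child $K'\in S$ of $K$, the claim reads $\nu_{K'}\le e(K')(1/t-1/\tilde e(K))$. Summing over such children proves it for $K$. So the claim follows by induction from the leaves.

Since $\tilde e\le e$, we get $t\nu_K\le e(K)$. Each member of $S\setminus S^*$ lies in an element of $P^*\cap S$, and there are at least $\nu$ such members. Hence $t\nu\le F(P^*;r)$.

The elements of $P\setminus S^*$ lie in elements of $P^*$, so together they contribute at most $F(P^*;r)$. The remaining elements of $P$ contribute
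$$
\sum_{K\in P\cap S^*}e(K)\le t\sum_{K\in P\cap S^*}\frac{e(K)}{\tilde e(K)}=t\sum_{K'\in S^*}\ \sum_{K\in P\cap S^*,\,K\subseteq K'}\frac{e(K)}{e(K')}\le t\nu,
$$
where terms with $e(K)=0$ are omitted. ∎

**Termination.** By dominated convergence, $F(P^*;r)\to0$ under uniform bisection. So Lemma 15 shows that step 3 terminates.

Let $m_j$ be the number of bisections in step 3 of pass $j$. Then $m_j\ge1$ if $E(T_j)>0$, and (2) applies. We verify (C3) and (C4) with $Q=E$ and $a_j=E(T_j)$.

**Condition (C3).** The stopping rule, monotonicity of $F$ and the triangle inequality give
$$
F(T_{j+1};r_{T_{j+1}})^{1/2}\le q^{1/2}F(T_j;r_{T_j})^{1/2}+C\|u_{T_{j+1}}-u_{T_j}\|.
$$
Lemmas 11 and 14 then yield $\sum_{j\ge\ell}E(T_j)^2\lesssim E(T_\ell)^2$. This is (C3). It also shows that the tail sums contract by a fixed factor in each step, which gives R-linear convergence.

**Condition (C4).** Let $T=T_j$ with $E(T)>0$. Let $T'\ge T$ satisfy $E(T')\le\lambda E(T)$, and put $m=N(T')-N(T)\ge1$. Take $w$ from (13) and $R$ from Proposition 13. Let $R^+$ be the set of elements of $T$ touching an element of $R$.

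Form $P^*$ from $T'$ by applying $k$ generations of bisection to every element contained in $\bigcup R^+$. There are $\#R^++m$ such elements, so
$$
N(P^*)-N(T)\le m+2^k(\#R^++m)\le C_{k,\varepsilon}\,m .
$$
On these elements of $T'$, apply (G3) with $t=2^{-k/(d-1)}\delta h_K$, followed by (8) on $T'$. On the elements of $T\setminus R^+$, apply (G3) with $t=\delta h_K$, followed by Proposition 13. This gives
$$
F(P^*;Vw)\lesssim\big(2^{-k/(d-1)}+\varepsilon^2\big)\|w\|^2 .
$$
Moreover, $F(P^*;r_{T'})\lesssim\lambda^2E(T)^2$. By (13) and Lemma 14,
$$
F(P^*;r_T)\le C\big(\lambda^2+2^{-k/(d-1)}+\varepsilon^2\big)F(T;r_T),
$$
with $C$ independent of $\lambda,k,\varepsilon$. Fix these three parameters so that the factor is at most $q/2$. By Lemma 15, step 3 stops after at most $2C_{k,\varepsilon}m$ bisections. This is (C4), and Theorem 6 completes the proof. ∎

## 7. Proofs of Theorems 2 and 3

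**Proof of Theorem 2(a).** We apply Corollary 8. Axioms (A1) and (A2) follow from the triangle inequality and (8) on $T'$, with $q_0=2^{-1/(2d-2)}$. Axiom (A3) follows from Lemma 14 and (G3). Axiom (A4) follows from Lemma 11 and (A3), and (M) is Proposition 12.

Suppose that $T'\ge T$, $\eta(T)>0$ and $\eta(T')\le\lambda\eta(T)$. The set $R$ from Proposition 13 satisfies $T\setminus R\subset T'$. By (13),
$$
\eta_T(T\setminus R)\le\eta(T')+\varepsilon\|w\|\le(\lambda+C\varepsilon)\,\eta(T).
$$
Choosing $(\lambda+C\varepsilon)^2\le1-\theta$ proves (R$_\theta$). ∎

**Proof of Theorem 2(b).** The Haar functions have mean zero, and (8) on $\widehat T$ gives $\|\varphi_{K,i}\|\gtrsim h_K^{1/2}\|\varphi_{K,i}\|_K$. Hence $\tau(K;g)\lesssim h_K^{-1/2}\|g-g_K\|_K$, where $g_K$ is the mean of $g$ on $K$. The Poincaré inequalities in $H^1$ and $H^{1/2}$ give
$$
\tau(K;g)\lesssim h_K^{1/2}\|\nabla_\Gamma g\|_K,\qquad\sum_{K\in T}\tau(K;g)^2\lesssim\|g\|_{1/2}^2. \tag{14}
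$$
It is known that $\|u_{\widehat T}-u_T\|\simeq\tau(T)$; see [PRS, Section 3]. Saturation therefore gives $E(T_j)\lesssim\tau(T_j)$.

We apply Theorem 6 with $Q=E$. The Haar functions of marked elements belong to $X_{T_{j+1}}$, so $\tau(K;r_{T_{j+1}})=0$ for $K\in M_j$. By (14),
$$
a_j=\tau_{T_j}(M_j)\lesssim\|u_{T_{j+1}}-u_{T_j}\|,
$$
and Lemma 11 gives (C3).

Now let $T=T_j$ with $E(T)>0$, and let $T'\ge T$ satisfy $E(T')\le\lambda E(T)$. Apply the second bound in (14) to $r_{T'}$ and the first to $Vw$. With $R$ from Proposition 13,
$$
\tau_T(T\setminus R)\lesssim E(T')+\varepsilon\|w\|\lesssim(\lambda+\varepsilon)\,\tau(T).
$$
Thus (R$_\theta$) holds for every $\theta<1$, and Lemma 7 gives (C4) for both markings. ∎

For Theorem 3 we need the meet inequality for continuous elements.

**Lemma 16.** *Let $X_T$ be the space of continuous piecewise polynomials of degree $p\ge1$ that vanish on the boundary. Then (M) holds in the interpolation space $[L^2,H^1_0]_s$ for every $s\in[0,1]$.*

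*Proof.* Let $Y$ be the union of the elements of $T\wedge T'$ that belong to $T'$. Define a projection $J$ onto $X_T$ of Scott–Zhang type as follows. Values at boundary nodes are zero. At any other Lagrange node $z$, choose an element of $T$ containing $z$, and evaluate at $z$ the $L^2$-projection onto polynomials on that element. If $z\in Y$, choose this element inside $Y$.

For any such choices, the usual scaling and Poincaré–Friedrichs arguments show that $J$ is uniformly bounded in $L^2$ and $H^1_0$. Hence it is uniformly bounded in the interpolation spaces.

If $v'\in X_{T'}$, then $Jv'=v'$ on $Y$. All other elements of $T\wedge T'$ belong to $T$. Thus $Jv'\in X_{T\wedge T'}$, and
$$
\operatorname{dist}(u,X_{T\wedge T'})\le\|u-Ju\|+\|J(u-v')\|\lesssim\operatorname{dist}(u,X_T)+\|u-v'\|.\qquad∎
$$

**Proof of Theorem 3.** (a) Axioms (A1)–(A4) and the equivalence $\eta\simeq Q$ are standard [CFPP], and Lemma 16 gives (M). The extended comparison lemma of [DS], which they verify for this discretization, states the following. For each $\theta<1$ there are $\lambda\in(0,1)$ and $C_\theta$ such that, if $T'\ge T$ and $\eta(T')\le\lambda\eta(T)$, then some $R\subset T$ satisfies
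$$
\eta_T(R)^2\ge\theta\,\eta(T)^2,\qquad\#R\le C_\theta(\#T'-\#T).
$$
This is (R$_\theta$), so Corollary 8 applies. For small $\theta$, the argument in (c) below replaces the use of [DS].

(b) Conditions (C1), (C2) and (R$_\theta$) carry over from $\eta$ to the equivalent quantity $Q$, and $\inf Q=0$. Lemma 7 gives (C4).

Under the interior vertex condition, the standard discrete lower bound holds [MNS, Li]. It is obtained by testing with the hat functions of the new vertices multiplied by polynomials of degree $p-1$, and it reads
$$
\eta_{T_j}(M_j)^2\lesssim\|\nabla(u_{T_{j+1}}-u_{T_j})\|_\Omega^2+\sum_{K\in T_j\setminus T_{j+1}}\operatorname{osc}(K)^2 .
$$
Bisection reduces $\operatorname{osc}^2$ at least by the factor $2^{-2/n}$. By Galerkin orthogonality, the right-hand side is therefore $\lesssim Q_j^2-Q_{j+1}^2$. Summation gives (C3), and Theorem 6 applies.

(c) Lemma 16 with $s=1/2$ gives (M) in $\widetilde H^{1/2}(\Gamma)$. Axioms (A1)–(A4) are proved in [FFKMP, CFPP], together with discrete reliability: for $T\le T'$ there is a set $R$ with $T\setminus T'\subset R\subset T$ such that
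$$
\#R\lesssim\#(T\setminus T'),\qquad\|u_{T'}-u_T\|\lesssim\eta_T(R).
$$
With (A1), this gives $\eta(T)\le\eta(T')+C\eta_T(R)$. Hence (R$_\theta$) holds with $\lambda=1/2$ for all $\theta\le(2C)^{-2}$, and Corollary 8 applies. ∎

The argument in (c) applies to any quasi-optimal discretization that satisfies (A1)–(A4) and discrete reliability, and that uses the spaces of Proposition 12 or Lemma 16.

## 8. Proof of Theorem 4

Mesh closure is local: each element created by refining $K'$ lies within a fixed multiple of its own diameter from $K'$ [BDD, St2]. Take a fine uniform mesh, an element $K$ of it, and a small open disc $\omega\subset\Gamma$ far from $K$. Then there are meshes that contain $K$ and are arbitrarily fine on $\omega$.

**A Runge-type density argument.** We claim that
$$
\{f-Vv:\ f,v\in C_c^\infty(\omega)\}\quad\text{is dense in }H^{1/2}(\Gamma).
$$
Suppose that $z\in H$ annihilates this space. Then $z=0$ and $Vz=0$ on $\omega$. The potential $Z$ of $z$ is harmonic in the connected open set $(\mathbb R^3\setminus\Gamma)\cup\omega$ and vanishes on $\omega$. It is even in the normal variable, so its normal derivative also vanishes on $\omega$. Unique continuation gives $Z=0$, and hence $z=0$. This proves the claim.

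**Construction of the data.** Choose a smooth function $g$ of mean zero, supported inside one element of the $k$-fold uniform refinement of $K$. Normalize it so that $z=V^{-1}g$ has $\|z\|=1$. By taking the support small enough, we ensure that
$$
h_K^{1/2}\|\nabla_\Gamma g\|_K>2/\varepsilon .
$$
By the density statement and interpolation, there are meshes $T_i\ni K$, continuous $T_i$-piecewise affine functions $f_i$, and functions $v_i\in X_{T_i}$ such that $f_i-Vv_i\to g$ in $H^{1/2}(\Gamma)$. The exact solutions satisfy
$$
V^{-1}f_i=v_i+z+o(1)\quad\text{in }H .
$$
Since $g\perp X_{T_i^{(k)}}$, the function $z$ is energy-orthogonal to $X_{T_i^{(k)}}$. The Galerkin errors on $T_i$ and on $T_i^{(k)}$ are therefore both equal to $z+o(1)$, and their norms both tend to $1$.

Finally, the residuals on $T_i$ converge to $g$ in $H^{1/2}(\Gamma)$. Lower semicontinuity gives
$$
\liminf_i\eta(T_i)\ge h_K^{1/2}\|\nabla_\Gamma g\|_K>2/\varepsilon .
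$$
Take $T=T_i$ and $f=f_i$ with $i$ large. ∎
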